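\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\ol{\overline}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Rm{\operatorname{Rm}}
\def\Av{\operatorname{Av}}
\def\II{\mathrm{II}}
\def\pf{\noindent{\it Proof:}~}
\def\epf{\hfill$\square$\medskip}

\begin{document}

\title{\textbf{\Large Singular points of area-minimizing surfaces\\
and isotropic curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{MSC Classification 49Q05, 49Q15, 53A10, 53C38}

\begin{abstract}
An area-minimizing surface in a Riemannian three-manifold is smooth
and embedded. In higher codimension it may have branch points and
self-intersections, as complex curves do. We show that their
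occurrence is governed by the ambient curvature. In a four-manifold
of positive isotropic curvature, such as the round sphere, every
area-minimizing two-dimensional integral current is smooth and
embedded away from its boundary. The same holds in every ambient
dimension for calibrated currents, and for surfaces which minimize
area modulo two; for the latter, positive sectional curvature also
suffices. Conversely, every point at which some isotropic curvature
is negative is a singular point of an area-minimizing surface.
\end{abstract}

\section{Introduction}

Let $(M^n,g)$ be a smooth Riemannian manifold. When Plateau's problem
is posed in $M$ for oriented surfaces of unrestricted topological
type, its solution is a two-dimensional integral current $T$. We call
$T$ {\bf area-minimizing} if each point $p$ of
${\rm spt}\,T\setminus{\rm spt}\,\partial T$ has a neighborhood in
which the mass of $T$ cannot be lowered by adding a compactly
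supported integral cycle. Such a point $p$ is {\bf regular} if
${\rm spt}\,T$ is a smooth embedded surface near $p$, and
{\bf singular} otherwise.

For $n=3$ there are no singular points, a result which goes back to
Fleming \cite{Fl}. For $n\geq4$, Federer \cite{F65} observed that
complex curves in a K\"ahler manifold minimize area, whatever their
singularities. By the work of Almgren \cite{Alm}, Chang \cite{Ch} and
De Lellis, Spadaro and Spolaor \cite{DSS}, singular points are always
isolated branch points or points of self-intersection; see \cite{KW}
for recent progress on currents of higher dimension. White showed
that they disappear for generic data: see \cite{W85} for unoriented
surfaces, and \cite{W19} for homologically minimizing cycles in a
generic metric.

These results leave open the problem of deciding whether singular
points can occur in a {\it given} manifold. To our knowledge the
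answer has been unknown even for the round sphere $S^4$, and no
manifold of dimension $n\geq4$ has been known in which all
area-minimizing surfaces are regular.

The answer involves a curvature introduced by Micallef and Moore
\cite{MM}. Let $\Rm$ be the curvature tensor at $p$, regarded as a
symmetric bilinear form on $\Lambda^2T_pM$, with the sign which makes
it positive on the sphere. Extend $\Rm$ and the inner product
$a\cdot b$ complex-bilinearly to $T_pM\otimes\C$, and put
$$K(a,b):=\Rm(a\wedge b,\ol a\wedge\ol b).$$
If $a,b$ are linearly independent and
$a\cdot a=a\cdot b=b\cdot b=0$, their span is an
{\bf isotropic plane} and $K(a,b)$ is an {\bf isotropic curvature}.
Every isotropic plane is spanned by vectors $E_1+iE_2$ and $E_3+iE_4$
with $E_1,\dots,E_4$ orthonormal. In terms of the sectional
curvatures $K_{ij}$,
\begin{equation}\label{iso}
K(E_1+iE_2,E_3\pm iE_4)=K_{13}+K_{14}+K_{23}+K_{24}\mp2R_{1234}.
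\end{equation}
We say that $M$ has {\bf positive isotropic curvature} at $p$ if all
these numbers are positive. This is the case everywhere on $S^4$, on
$S^3\times\R$, and on any strictly quarter-pinched manifold
\cite{MM}.

The principal result of this paper is the following.

\begin{thm}\label{main}
Let $T$ be an area-minimizing two-dimensional integral current in
$M^4$. If $M$ has positive isotropic curvature at $p$, then $p$ is
not a singular point of $T$. In particular, in a four-manifold of
positive isotropic curvature, every area-minimizing surface is smooth
and embedded away from its boundary.
\end{thm}

The curvature hypothesis is sharp. Complex curves in $\R^4$ show that
``positive'' cannot be replaced by ``nonnegative''. Moreover, in any
manifold, a point at which one isotropic curvature is negative is a
singular point of some area-minimizing surface (Theorem
\ref{converse}). For every $n\geq4$ we obtain the conclusion of
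Theorem \ref{main} provided that $2T$ minimizes area, as it does when
$T$ is calibrated (Theorem \ref{double}). We also obtain it, for
every $n$, for unoriented surfaces, where positive sectional
curvature serves equally well (Theorem \ref{modtwo}).

Our starting point is the method of Osserman \cite{O} and Gulliver
\cite{G73} in codimension one, as presented in \cite{G13}; Gao
\cite{Gao} has recently carried it to the boundary. One finds the
leading term of the difference between sheets at a branch point, and
then cuts the sheets apart and rejoins them differently. If the
difference vanishes, the mapping factors through a branched covering.
In higher codimension the sheets have no curve in common along which
to cut. Instead, we factor the mapping {\it approximately} through a
branched covering, and rejoin the sheets by smoothing the complex
curve which describes their separation. For a complex curve in $\C^2$
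this changes the area only through a small correction at the
boundary. In $M$ there is in addition a curvature term, and it is of
larger order than that correction.

The use of a central surface between the sheets is due to Almgren
\cite{Alm} and Chang \cite{Ch}; an elementary version suffices here.
That the leading term of the separation must be conformal was found
by Micallef and White \cite{MW}. That a complex family of variations
brings out the isotropic curvature is the idea of \cite{MM}.

\section{Analysis of singular points}\label{anal}

For a mapping $f$ of a Riemann surface into $M$, write $A(f)$ for its
area and $E(f)=\frac12\int|df|_g^2$ for its energy. Then
$A(f)\leq E(f)$, with equality when $f$ is conformal. As in
\cite{G13}, a nonconstant conformal harmonic mapping is called a
{\bf CMS}. We shall rely on three known results.

\begin{thm}\label{known}
{\rm (a) (\cite{Ch}, \cite{DSS}.)} Near a point
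$p\in{\rm spt}\,T\setminus{\rm spt}\,\partial T$, an area-minimizing
current $T$ is a finite sum, with positive integer multiplicities, of
oriented disks which meet only at $p$. Each disk is parameterized by
an injective CMS which takes $0$ to $p$ and is an immersion away from
$0$.

{\rm (b) (\cite{MW}, \S1, following \cite{HW} and \cite{G73}.)} Near
a branch point, a CMS is a multivalued graph with bounded gradient
over its tangent plane. The difference of two of its sheets either
vanishes identically or vanishes only to finite order at the branch
point. The same alternative holds for two immersed minimal disks
which are tangent at a point.

{\rm (c) (\cite{Mo}.)} If the sum of two oriented planes through the
origin of $\R^n$ minimizes area, then both are complex lines, with
their complex orientation, for some orthogonal complex structure on
their span.
\end{thm}

Let $\Sigma$ be a disk or the disjoint union of two disks, and let
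$f:\Sigma\to M$ be a CMS taking each center to $p$. We say that $f$
is {\bf minimizing at $p$} if $p$ has a neighborhood $U$ with this
property: the restriction of $f$ to sufficiently small disks about
the centers has least area among smooth mappings of compact oriented
surfaces into $U$ with the same boundary values. Lowering the
multiplicities in Theorem \ref{known}(a) leaves a current which still
minimizes area, because the masses add. So any one or two of those
disks are minimizing at $p$.

We consider three configurations of mutually tangent sheets:
\begin{itemize}
\item[(I)] two immersed disks $f_1,f_2$ which meet only at $p$, and
have the same oriented tangent plane there (we then put $m=1$);
\item[(II)] two copies of an injective disk $f_1$ with a branch point
of order $m-1\geq1$ at $0$;
\item[(III)] one copy of such a disk.
\end{itemize}

We work in normal coordinates at $p$. The symbol $O_k(|t|^\alpha)$
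denotes a function whose derivatives of order $j\leq k$ with respect
to $t,\ol t$ are $O(|t|^{\alpha-j})$. A prime denotes $d/dt$.

\begin{lem}\label{normal}
In each configuration there are integers $q\geq2$, $\mu\geq1$ and
$N$, with $\nu:=N/q>\mu$, and a conformal parameter $w$ on each disk,
as follows. In cases {\rm (I)} and {\rm (II)}, $q=2$, $N$ is even,
and we put $t=w$. In case {\rm (III)}, $m=q\mu$, $N$ is prime to $q$,
and we put $t=w^q$. Thus $\Sigma$ has $q$ sheets over the $t$-plane.
We have $f=f_0(t)+\xi$, where $f_0$ is a smooth mapping whose tension
field is $O(|t|^{2\mu+\nu})$, and
\begin{equation}\label{expand}
f_0=2\re F_0+O_2(|t|^{3\mu}),\qquad
\xi=2\re\Phi+O_2(|t|^{\nu+2\mu}).
\end{equation}
Here $F_0=at^\mu+\cdots$ is a polynomial in $t$, and
$\Phi=bt^\nu+\cdots$ is a polynomial in $w$ on each disk, whose mean
over the $q$ sheets is zero. The dots stand for terms of higher
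order, and $t^\nu$ means $\pm w^\nu$ on the two disks, or $w^N$ in
case {\rm (III)}. The vectors $a,b\in\C^n$ are linearly independent,
and
\begin{equation}\label{ab}
a\cdot a=a\cdot b=0,\qquad \ol a\cdot F_0=t^\mu,\qquad
\ol a\cdot\Phi=0.
\end{equation}
Finally, if $\sharp$ denotes subtraction of the mean over the sheets,
\begin{equation}\label{null}
2F_0'\cdot\Phi'+(\Phi'\cdot\Phi')^\sharp=O(|t|^{\nu+3\mu-2}).
\end{equation}
\end{lem}

\pf
A CMS is smooth and satisfies
$f_{w\ol w}+\Gamma(f)(f_w,f_{\ol w})=0$, where the Christoffel symbols
$\Gamma$ vanish at $0$. Call the terms of its Taylor series which do
not contain $\ol w$ the {\it pure part} of $f$. The equation
determines the mixed terms recursively. So each formal series $F(w)$
without constant term is the pure part of a unique real formal
solution $H[F]$. By uniqueness, $H$ commutes with holomorphic
substitutions in $w$. If $F$ and $\widetilde F$ are $O(w^m)$, the
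equation shows that the mixed part of $H[F]-H[\widetilde F]$ has
order at least $2m$ more than $H[F]-H[\widetilde F]$ itself. Hence,
if $F-\widetilde F$ has order $d$,
\begin{equation}\label{formal}
H[F]-H[\widetilde F]=2\re(F-\widetilde F)+O(|w|^{d+2m}).
\end{equation}

The pure part of each of our disks is $F=aw^m+\cdots$ with $a\neq0$,
and conformality gives $a\cdot a=0$. Scale $w$ so that
$\ol a\cdot a=1$, with the same $a$ for both disks. After a formal
change of parameter, $\ol a\cdot F=w^m$. This change can be realized
to any finite order by a conformal change of parameter.

In case (II), parameterize the second copy by
$f_2(w)=f_1(e^{2\pi i/m}w)$. In cases (I) and (II), the normalized
pure parts $F_1,F_2$ are distinct. Otherwise two different sheets
would agree to infinite order, and hence coincide by Theorem
\ref{known}(b). Put $\mu=m$, $F_0=\frac12(F_1+F_2)$ and
$\Phi=\pm\frac12(F_1-F_2)$, and let $\nu$ be the order of $\Phi$.

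In case (III), for the same reason, $F(\zeta w)\neq F(w)$ whenever
$\zeta^m=1$ and $\zeta\neq1$. So the exponents occurring in $F$ have
no common divisor. Let $N$ be the first exponent at which their
greatest common divisor drops to $1$, and let $q$ be the greatest
common divisor of the preceding ones. Let $F_0(t)$ collect the terms
of $F$ whose exponents are divisible by $q$, and $\Phi$ the others.

Now truncate $F_0$, $\Phi$ and $H[F_0]$ at a high order, and let
$f_0$ be the truncation of $H[F_0]$. Then \eqref{expand} follows from
\eqref{formal}.

Write $h(f)=g(f_t,f_t)$ for the Hopf differential. Since
$g_{ij}-\delta_{ij}$ vanishes to second order at $0$, any mappings
$\widetilde f=O_1(|t|^\mu)$ and $v=O_1(|t|^\nu)$ satisfy
\begin{equation}\label{hopf}
h(\widetilde f+v)-h(\widetilde f)
=2\widetilde f_t\cdot v_t+v_t\cdot v_t+O(|t|^{\nu+3\mu-2}).
\end{equation}
Take $\widetilde f=f_0$ and $v=\xi$. We have $h(f)=0$, and $h(f_0)$
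is the same on all sheets. Subtracting the mean gives \eqref{null},
whose leading term yields $a\cdot b=0$. Since $b\neq0$ and
$\ol a\cdot b=0$, the vectors $a,b$ are independent.
\epf

\section{Rejoining the sheets}\label{rejoin}

We keep the notation of Lemma \ref{normal}. In polynomials of two
complex variables $(t,y)$, we give $t$ the {\bf weight} $1$ and $y$
the weight $\nu$. The comparison surfaces depend on three choices,
which will be made in later sections:
\begin{itemize}
\item a function $\eta=t^\nu+\cdots$ on $\Sigma$, polynomial in $w$;
\item a polynomial mapping $G:\C^2\to\C^n$, equal to $by$ plus terms
of higher weight, such that for some $\sigma>\nu$,
$$r:=\xi-2\re G(t,\eta)=O_2(|t|^\sigma);$$
\item a monomial $Q(t,y)$, of weight $N-\nu-\lambda$ with
$\lambda>0$.
\end{itemize}
In all cases but one we shall take $Q=1$, so that
$\lambda=N-\nu\geq\nu$.

Let $P(t,y)$ be the product of $y-\eta$ over the $q$ sheets. It is a
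polynomial, equal to $y^q-t^N$ plus terms of higher weight. Fix a
small $\rho>0$, and from now on restrict $f$ to $\{|t|\leq\rho\}$.
For
$$\eps=s^{\nu+\lambda}e^{i\theta},\qquad 0<s\ll\rho,$$
let $\Sigma_\eps$ be the normalization of the curve
$\{P=\eps Q,\ |t|\leq\rho\}$. It is a $q$-sheeted branched covering
of the $t$-disk. In the {\bf rescaled variables} $\tau=t/s$ and
$Y=y/s^\nu$, its equation converges as $s\to0$ to
$Y^q-\tau^N=e^{i\theta}Q(\tau,Y)$. We write $\Av$ for the average
over $\theta$, with $s$ fixed.

The $q$ values of $\eta$ over a point $t$ are separated by distances
comparable to $|t|^\nu$. Apply the implicit function theorem to
$y/t^\nu$. It gives a constant $R_0\geq2$ such that for
$R_0s\leq|t|\leq\rho$, each value of $\eta$ continues to a simple
root $y_\eps$ of $P=\eps Q$, holomorphic in $t$ and $\eps$, with
\begin{equation}\label{roots}
y_\eps-\eta=|\eps|\,O_1(|t|^{-\lambda}),\qquad
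\frac{\partial y_\eps}{\partial\eps}\Big|_{\eps=0}
=\frac{Q}{P_y}(t,\eta).
\end{equation}
In this way we identify the parts of $\Sigma_\eps$ and $\Sigma$ which
lie over that annulus.

Let $u_\eps=2\re G(t,y)$ on $\Sigma_\eps$, and $u_0=2\re G(t,\eta)$
on $\Sigma$. These are harmonic as mappings into Euclidean space. Fix
a smooth function $\chi$ which is $0$ on $[0,1]$ and $1$ on
$[2,\infty)$, and put $\chi_s=\chi(|t|/R_0s)$ and
$\psi=\chi(2|t|/\rho)$. The {\bf comparison surface} is
\begin{equation}\label{comp}
f_\eps:=f_0(t)+\xi_\eps,\qquad
\xi_\eps:=u_\eps+\chi_sr-\psi\,(u_\eps-u_0).
\end{equation}
It is smooth on $\Sigma_\eps$ and has the same boundary values as
$f$.

To compute its energy, write $D(v)=\frac12\int|\nabla v|^2$ for the
Euclidean Dirichlet integral. The rest of the energy density, at a
point $z\in\R^n$ and with partial derivatives $Z=(Z_1,Z_2)$, is
$$L(z,Z)=\frac12\sum_{i=1}^2\big(g_z(Z_i,Z_i)-|Z_i|^2\big).$$
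By the expansion of the metric in normal coordinates,
\begin{equation}\label{Lfour}
L=L_4+O(|z|^3|Z|^2),\qquad
L_4(z,Z):=-\frac16\sum_{i=1}^2\Rm(z\wedge Z_i,z\wedge Z_i).
\end{equation}
Let $v$ be a small smooth mapping of any $q$-sheeted branched
covering of the $t$-disk into $\R^n$. Expand the energy density about
$f_0$, and integrate the linear term by parts:
\begin{equation}\label{split}
E(f_0(t)+v)=qE(f_0)+\oint g(\partial_nf_0,v)+D(v)+\int W(v).
\end{equation}
Here derivatives and integrals are taken with respect to $t$ on each
sheet, $\partial_n$ is the outer normal derivative, and
$$W(v)=L(f_0+v,\nabla f_0+\nabla v)-L(f_0,\nabla f_0)
-dL_{(f_0,\nabla f_0)}(v,\nabla v)-g(\mathcal T,v),$$
where $\mathcal T$ is the tension field of $f_0$. The first two terms
on the right of \eqref{split} are the same for $f$ and for all the
surfaces we compare with it.

The second derivatives $L_{zz}$, $L_{zZ}$ and $L_{ZZ}$ are bounded by
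constant multiples of $|Z|^2$, $|z||Z|$ and $|z|^2$. We draw two
consequences. First, fix $R$, and suppose that over
$\{|t|\leq Rs\}$ we have $v=O(s^\nu)$ and $D(v)=O(s^{2\nu})$. Then
$|W(v)|\leq Cs^{2\mu}(s^{2\nu-2}+|\nabla v|^2)$ there, so that
\begin{equation}\label{inner}
\int_{|t|\leq Rs}|W(v)|=O(s^{2\mu+2\nu}).
\end{equation}
This applies to $\xi$. It also applies to $\xi_\eps$, since the
Dirichlet integral of $u_\eps$ is a boundary integral. Second, for
$2R_0s\leq|t|\leq\rho$ we have $\xi_\eps-\xi=(1-\psi)(u_\eps-u_0)$.
This is harmonic in $\eps$, so it and its gradient have average zero.
Taylor's formula and \eqref{roots} give
\begin{align}
|W(\xi_\eps)-W(\xi)|&\leq C|\eps|\,|t|^{2\mu+\nu-\lambda-2},
\label{outer1}\\
|\Av W(\xi_\eps)-W(\xi)|&\leq C|\eps|^2|t|^{2\mu-2\lambda-2}
\label{outer2}
\end{align}
on this annulus, with $C$ independent of $s$ and $\rho$.

\begin{lem}\label{dirichlet}
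We have $D(\xi_\eps)=B(\eps)+O(s^{2\sigma})$, where $B$ is a smooth
function of $\eps$ near $0$, and $B(0)=D(\xi)$. If $\dot u$ denotes
the part of $u_\eps-u_0$ which is real-linear in $\eps$, then the
linear part of $B$ is
\begin{equation}\label{linear}
\frac12\oint(u_0\cdot\partial_n\dot u-\dot u\cdot\partial_nu_0)
+\oint(r\cdot\partial_n\dot u-\dot u\cdot\partial_nr)
+\int\psi\,\dot u\cdot\Delta r.
\end{equation}
\end{lem}

\pf
Put $v=\chi_sr-\psi(u_\eps-u_0)$. Since $u_\eps$ is harmonic,
$$D(\xi_\eps)=\oint\big(\tfrac12u_\eps+v\big)\cdot\partial_nu_\eps
+D(v).$$
We may regard $v$ as defined on $\Sigma$. Replacing $\chi_s$ by $1$
changes $D(v)$ by $O(s^{2\sigma})$. The resulting expression
$B(\eps)$ involves $\eps$ only over $\{|t|\geq\rho/2\}$, where
$u_\eps$ is smooth in $\eps$. Differentiate at $\eps=0$, and
integrate $-\int\nabla r\cdot\nabla(\psi\dot u)$ by parts, to obtain
\eqref{linear}.
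\epf

We can now identify the effect of curvature.

\begin{thm}\label{mean}
Let $Q=1$. There is a constant $c_0=c_0(q,\mu,N)>0$ such that, as
$s\to0$,
$$\Av E(f_\eps)=E(f)-\big(c_0K(a,b)+o(1)\big)s^{2\mu+2\nu}
+O(s^{2\sigma}).$$
\end{thm}

\pf
We have $|\eps|=s^N$ and $N\geq2\nu>\mu+\nu$. Therefore
$$\Av B(\eps)-B(0)=O(|\eps|^2)=o(s^{2\mu+2\nu}).$$
It remains to treat the integral of $W$. Fix $R\geq2R_0$. Since
$\lambda>\mu$, inequality \eqref{outer2} shows that the region
$|t|\geq Rs$ contributes at most $CR^{2\mu-2\lambda}s^{2\mu+2\nu}$,
in absolute value, to $\Av\int W(\xi_\eps)-\int W(\xi)$.

On the region $|t|\leq Rs$, pass to the rescaled variables and put
$x=\tau^\mu$. Then $s^{-\mu}f_0\to2\re(ax)$ smoothly. Also
$s^{-\nu}\xi_\eps$ converges to the mapping $2\re(bY)$ on the curve
$Y^q=\tau^N+e^{i\theta}$, in $C^1$ away from the ramification points.
No Dirichlet energy concentrates at those points, because the energy
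over a small disk is given by a boundary integral. Since $\nu>\mu$,
it follows from \eqref{Lfour} that
$$s^{-2\mu-2\nu}\int_{|t|\leq Rs}W(\xi_\eps)\ \longrightarrow\
\int_{|\tau|\leq R}W_0,$$
boundedly in $\theta$. Here $W_0$ is the part which is quadratic in
$Y,\ol Y$ and their derivatives in the expression
$$L_4(z,\nabla z)=-\tfrac23\Rm(z\wedge z_\tau,\ol{z\wedge z_\tau}),
\qquad z=2\re(ax+bY).$$
The same holds for $\xi$, with the curve $Y^q=\tau^N$.

With primes now denoting $d/d\tau$, we have
\begin{align*}
z\wedge z_\tau={}&(xY'-x'Y)\,a\wedge b+\ol xY'\,\ol a\wedge b
+\ol Yx'\,\ol b\wedge a\\
&+\ol xx'\,\ol a\wedge a+\ol YY'\,\ol b\wedge b.
\end{align*}
If $x$ and $Y$ are multiplied by $e^{i\alpha_1}$ and $e^{i\alpha_2}$,
each term of $W_0$ is multiplied by $e^{i(j_1\alpha_1+j_2\alpha_2)}$
for some $j_1,j_2\in\{0,\pm2\}$. The first Bianchi identity gives
$\Rm(\ol a\wedge a,b\wedge\ol b)=K(a,\ol b)-K(a,b)$. So the terms
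with $j_1=j_2=0$ add up to
\begin{equation}\label{invariant}
-\tfrac23\big[K(a,b)(A_1-2A_2)+K(a,\ol b)(A_1+A_2)\big],
\end{equation}
where
\begin{align*}
A_1&=|xY'|^2+|x'Y|^2
=|x|^2\,\partial_\tau\partial_{\ol\tau}|Y|^2
+|Y|^2\,\partial_\tau\partial_{\ol\tau}|x|^2,\\
A_2&=2\re\big(\ol xx'Y\ol{Y'}\big)
=2\re\big(\partial_\tau|x|^2\,\partial_{\ol\tau}|Y|^2\big).
\end{align*}
The family of limit curves is invariant under
$(\tau,Y,\theta)\mapsto
(e^{i\alpha}\tau,e^{i\nu\alpha}Y,\theta+N\alpha)$, and so is the
curve $Y^q=\tau^N$. Since $j_1\mu+j_2\nu\neq0$ unless $j_1=j_2=0$,
the other terms of $W_0$ disappear after integration and averaging.

The expression \eqref{invariant} is linear in $|Y|^2$. Sum over the
sheets, average, and subtract the contribution of $Y^q=\tau^N$. The
effect is to replace $|Y|^2$ by
$$\beta(\tau)=q\big(\Av|\tau^N+e^{i\theta}|^{2/q}
-|\tau^N|^{2/q}\big).$$
By subharmonicity $\beta\geq0$, and $\beta(0)=q$. At infinity,
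$\beta=O_1(|\tau|^{2\nu-2N})$, so that
$I:=\int_\C\beta\,|x'|^2$ is finite and positive. Integrate by parts
on each curve. The combined boundary terms at $|\tau|=R$ are
$O(R^{2\mu+2\nu-2N})$, and tend to zero as $R\to\infty$. In the
limit, $A_1$ contributes $2I$ and $A_2$ contributes $-2I$. Thus
\eqref{invariant} contributes $-4IK(a,b)$. Letting first $s\to0$ and
then $R\to\infty$, we obtain the theorem with $c_0=4I$.
\epf

Sometimes more area can be saved by moving a ramification point of
$\Sigma_\eps$. The case $\kappa=\nu$ of the next lemma is the
condition $b\cdot b=0$ of Micallef and White \cite{MW}.

\begin{lem}\label{move}
Suppose that the part of lowest weight in the quadratic differential
$dG\cdot dG$ is $c\,dy\,d(t^\ell y^j)$, where $c\neq0$, $\ell\geq0$
and $1\leq j\leq q-1$. If $\kappa:=\ell+j\nu$ is less than both
$\sigma$ and $\mu+\nu$, then $f$ is not minimizing at $p$.
\end{lem}

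\pf
Take $Q=1$. By Theorem \ref{mean}, for each small $s$ there is a
$\theta$ with $E(f_\eps)\leq E(f)+o(s^{2\kappa})$. The estimates
below are uniform in $\theta$.

Choose $\tau_0$ with $\tau_0^N=-e^{i\theta}$. Near $(\tau_0,0)$ the
rescaled curve is a graph $\tau=\phi_s(Y)$ over a fixed small disk
$|Y|\leq2\delta$, on which $\xi_\eps=u_\eps$. As $s\to0$, $\phi_s$
approaches a function $\phi_0$ with $\phi_0(0)=\tau_0$ and
$\phi_0'=qY^{q-1}/(N\phi_0^{N-1})$; here primes denote $d/dY$. Let
$\chi_0(Y)$ be a cutoff function supported in $|Y|<2\delta$ and equal
to $1$ for $|Y|\leq\delta$. For a small complex number $\zeta$, we
keep the mapping $\xi_\eps$, but change the projection to the
$t$-disk into
$$\tau=\phi_s(Y)+\zeta\,Y^{q-1-j}\chi_0(Y).$$
The new projection is an orientation-preserving local diffeomorphism
on the annulus $\delta\leq|Y|\leq2\delta$, and is holomorphic
elsewhere. It is therefore a holomorphic $q$-sheeted branched
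covering for the conformal structure with Beltrami coefficient
$$\varkappa=\zeta\,Y^{q-1-j}\,\partial_{\ol Y}\chi_0/\phi_s'
+O(|\zeta|^2),$$
which is supported in that annulus. Formula \eqref{split} applies to
the new surface. By \eqref{inner}, the integral of $W$ changes by
$O(s^{2\mu+2\nu})$. The Dirichlet integral changes by
$$-4\re\int\varkappa\;\partial_Yu_\eps\cdot\partial_Yu_\eps
+O(|\zeta|^2s^{2\nu}),$$
where
$\partial_Yu_\eps\cdot\partial_Yu_\eps
=s^{\nu+\kappa}\big(c\,(\phi_0^\ell Y^j)'+o(1)\big)$. By Stokes'
theorem,
$$\int\partial_{\ol Y}\chi_0\;
\frac{Y^{q-1-j}(\phi_0^\ell Y^j)'}{\phi_0'}
=-\pi\operatorname*{Res}_{Y=0}
\frac{Y^{q-1-j}(\phi_0^\ell Y^j)'}{\phi_0'}
=-\frac{\pi jN}{q}\,\tau_0^{\ell+N-1}\neq0.$$
Take $|\zeta|$ to be a small constant times $s^{\kappa-\nu}$, and
choose its argument suitably. Then the energy decreases by at least a
fixed multiple of $s^{2\kappa}$. For small $s$, the new surface has
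energy, and hence area, less than $E(f)=A(f)$.
\epf

\section{Pairs of sheets}\label{pairs}

When only two sheets are involved, the dimension of $M$ plays no
role.

\begin{thm}\label{two}
Suppose that $M^n$ has positive isotropic curvature at $p$. Then none
of the following is minimizing at $p$:

{\rm (a)} configuration {\rm (I)}, configuration {\rm (II)}, or
configuration {\rm (III)} with $q=2$;

{\rm (b)} two immersed minimal disks through $p$ with different
oriented tangent planes.
\end{thm}

\pf
(a) Here $q=2$. Take $\eta=t^\nu$. Since $\Phi$ has mean zero,
$\Phi=\eta\,V(t)$ for a polynomial $V$ with $V(0)=b$. Take $G=yV(t)$;
by \eqref{expand} we may put $\sigma=\nu+2\mu$. If $b\cdot b\neq0$,
Lemma \ref{move} applies with $\ell=0$ and $j=1$. If $b\cdot b=0$,
then $a$ and $b$ span an isotropic plane by \eqref{ab}, so
$K(a,b)>0$. Theorem \ref{mean} then provides an $\eps$ with
$A(f_\eps)\leq E(f_\eps)<E(f)=A(f)$.

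(b) By \eqref{formal}, the two disks are $f_i=2\re F_i+r_i$, with
polynomials $F_i=a_iw+\cdots$ and remainders $r_i=O_2(|w|^3)$. For
$\eps=s^2e^{i\theta}$, put
$$\Sigma_\eps=\{w_1w_2=\eps,\ |w_1|\leq\rho,\ |w_2|\leq\rho\},\qquad
u_\eps=2\re\big(F_1(w_1)+F_2(w_2)\big).$$
Identify the half $\{|w_i|\geq s\}$ of this annulus with part of the
$i$-th disk, using $t=w_i$ as parameter. Define $f_\eps$ by
\eqref{comp}, with $f_0=0$, $R_0=2$, and $r=r_i$ on the $i$-th half.
The proof of Lemma \ref{dirichlet}, with $\sigma=3$, gives
$\Av D(f_\eps)=D(f)+O(s^4)$. The integrals of $L$ over the regions
$|t|\leq4s$ are $O(s^4)$. The integral of $L$ over $|t|\geq\rho/2$ is
smooth in $\eps$, so its average also changes by $O(s^4)$.

On the rest of the first half, $f_\eps=f_1+2\re F_2(\eps/t)$. Expand
$L$ about $f_1$. The linear term has average zero. The quadratic term
and the remainder add up to
$$W_0+O\big(|\eps|^2|t|^{-1}+|\eps|^3|t|^{-4}\big),$$
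where $W_0$ is formed as before, with $a=a_1$, $b=a_2$, $x=t$ and
$Y=\eps/t$. The integral of the error is $O(s^4)$. Averaging over
$\theta$ and $\arg t$ reduces $W_0$ to \eqref{invariant}. Now
$A_1=-A_2=2|\eps|^2/|t|^2$, so \eqref{invariant} equals
$-4K(a_1,a_2)|\eps|^2/|t|^2$. The second half contributes equally,
and we conclude that
\begin{equation}\label{node}
\Av E(f_\eps)=E(f)-16\pi K(a_1,a_2)\,s^4\log\frac1s+O(s^4).
\end{equation}

If the pair were minimizing at $p$, then by dilation the sum of its
tangent planes would minimize area in $\R^n$. By Theorem
\ref{known}(c), $a_1$ and $a_2$ would span an isotropic plane. Then
$K(a_1,a_2)>0$, and \eqref{node} gives a contradiction.
\epf

\begin{thm}\label{double}
Let $T$ be an area-minimizing two-dimensional integral current in
$M^n$, $n\geq4$, and suppose that $M$ has positive isotropic
curvature at $p$. If $p$ is singular, then one of the disks of
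Theorem \ref{known}{\rm (a)} has a branch point of order at least
two, and $2T$ does not minimize area in any neighborhood of $p$. In
particular, $p$ is not singular if $T$ is calibrated.
\end{thm}

\pf
Theorem \ref{two} shows that at most one of the disks is immersed.
Since $p$ is singular, some disk has a branch point. Its order is not
one, for $m=2$ forces $q=2$. If $2T$ minimized area near $p$, two
copies of that disk would be minimizing at $p$. This is configuration
(II), which has been excluded.
\epf

Unoriented surfaces of least area are described by flat chains modulo
two. For them we may orient each sheet as we please, and a weaker
hypothesis is enough.

\begin{thm}\label{modtwo}
Let $T$ be a two-dimensional flat chain which minimizes area modulo
two in $M^n$, $n\geq4$. Suppose that
$K_{13}+K_{14}+K_{23}+K_{24}>0$ for all orthonormal $E_1,\dots,E_4$
at $p$. Then $p$ is not a singular point of $T$. In particular, if
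$M$ has positive sectional curvature or positive isotropic curvature,
then $T$ is smooth and embedded away from its boundary.
\end{thm}

\pf
We recall the local structure of $T$ at an interior point $p$. Each
tangent cone minimizes area modulo two, and is a sum of planes of
multiplicity one which meet only at the origin (\cite{F70},
\cite{Mo}). Their number is the density of $T$ at $p$. Allard's
regularity theorem \cite{All}, applied in annuli about $p$, shows
that in a punctured neighborhood ${\rm spt}\,T$ has that many smooth
components. The closure of each component is stationary and has
density one at $p$, so it is a smooth disk, again by \cite{All}.

If $p$ is singular, there are at least two such disks. They are
minimizing at $p$ for both choices of relative orientation, since an
oriented comparison surface may be reduced modulo two. Reversing the
second disk replaces $a_2$ by $\ol a_2$. By Theorem \ref{known}(c),
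$a_1\cdot a_2=a_1\cdot\ol a_2=0$, so the two tangent planes are
orthogonal. By \eqref{node}, $K(a_1,a_2)\leq0$ and
$K(a_1,\ol a_2)\leq0$. Adding these inequalities and using
\eqref{iso}, we contradict the hypothesis.
\epf

\section{Calibrated double points}\label{calib}

We next show that the sign of the isotropic curvature is the true
obstruction. A {\bf calibration} is a closed $2$-form whose value on
every orthonormal pair is at most one. A surface on which it
restricts to the area form minimizes area, together with all its
multiples, by Stokes' theorem.

\begin{thm}\label{converse}
Suppose that some isotropic curvature of $M^n$ at $p$ is negative.
Then there are two embedded minimal disks, meeting only at $p$ and
with orthogonal tangent planes there, whose sum is calibrated by a
smooth form near $p$.
\end{thm}

\pf
Choose orthonormal vectors with $K_0:=K(E_1+iE_2,E_3+iE_4)<0$. There
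are minimal disks $\Sigma_1$ and $\Sigma_2$, tangent at $p$ to
$E_1\wedge E_2$ and $E_3\wedge E_4$, whose second fundamental forms
vanish at $p$. Indeed, after a large dilation the metric is nearly
Euclidean. The implicit function theorem then gives a minimal graph
over the unit disk with the boundary values of any small harmonic
polynomial of degree at most two. A second application selects the
polynomial so that the value, gradient and trace-free Hessian of the
graph vanish at $0$.

In normal coordinates, let $f_1(x)$ and $f_2(y)$, $x,y\in\C$, be the
graph parameterizations of these disks. Then $f_1(x)+f_2(y)$
parameterizes a four-dimensional submanifold $M'$, with coordinates
$z=(x,y)$, in which $\Sigma_1=\{y=0\}$ and $\Sigma_2=\{x=0\}$. Its
second fundamental form $\II$ vanishes at $p$. So its curvature at
$p$ is the restriction of that of $M$. Its metric is Euclidean up to
$O(|z|^2)$. We first construct a calibration on $M'$.

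Let $\omega_x,\omega_y$ be the Euclidean area forms of the two
factors of $\C^2$, and let $\omega_0=\omega_x+\omega_y$. Choose
orthogonal self-dual forms $\omega_1,\omega_2,\omega_3$ of length
$\sqrt2$ on $M'$, with $\omega_1=\omega_0+O(|z|^2)$ and
$\omega_2+i\omega_3=dx\wedge dy+O(|z|^2)$. For a small complex
function $\Lambda$, the form
$$\omega=\sqrt{1-|\Lambda|^2}\,\omega_1
+\re\big(\Lambda(\omega_2+i\omega_3)\big)$$
equals $g(J\cdot,\cdot)$ for an orthogonal almost complex structure
$J$. The requirement that $\omega$ restrict to the area form of
$\Sigma_i$ determines $\Lambda=\Lambda_i=O(|z|^2)$ along $\Sigma_i$.
We take
$$\Lambda=\Lambda_1(x)+\Lambda_2(y)
+c_1x\ol y+c_2\ol xy+c_3\ol x\,\ol y,$$
with complex constants to be chosen.

Write $d\omega=\iota_V(\omega_x\wedge\omega_y)$ for a vector field
$V$; then $V(0)=0$. The integral of $\omega$ is at most the area,
with equality on $\Sigma_i$. Since $\Sigma_i$ is minimal, it is
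stationary for that integral too. This says that $V$ is tangent to
$\Sigma_i$ along $\Sigma_i$. Consequently the linear part of
$d\omega$ is $\alpha_1\wedge\omega_y+\alpha_2\wedge\omega_x$, where
\begin{align*}
\alpha_1&=\re(B_1x\,dx+C_1\ol x\,dx),&
\alpha_2&=\re(B_2y\,dy+C_2\ol y\,dy)
\end{align*}
for complex constants $B_i,C_i$. Closedness gives $\im(C_1+C_2)=0$.
The terms containing $c_1,c_2,c_3$ add $(-2ic_1,2ic_2,-2ic_3,2ic_3)$
to $(B_1,B_2,C_1,C_2)$. So we may arrange that $B_1=B_2=0$ and that
$C_1=C_2$ is real. That is, for a real number $c$,
$$d\omega=c\,d\beta_0+O(|z|^2),\qquad
\beta_0:=|x|^2\omega_y+|y|^2\omega_x.$$

The Weitzenb\"ock formula determines $c$. The form $\omega$ has
constant length and $\nabla\omega=0$ at $p$. Hence at $p$,
$$\langle(dd^*+d^*d)\omega,\omega\rangle
=2(K_{13}+K_{14}+K_{23}+K_{24})-4R_{1234}=2K_0.$$
By self-duality the left side is $2\langle d^*d\omega,\omega\rangle$,
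which depends only on the linear part of $d\omega$. Since
$d\beta_0=d(|z|^2\omega_0)$, it equals
$-c\,(\Delta|z|^2)\,|\omega_0|^2=-16c$. Therefore $c=-K_0/8>0$.

For tangent vectors $v,v'$ of $M'$ at $z$, put
\begin{gather*}
e_x=|dx(v)|^2+|dx(v')|^2,\qquad e_y=|dy(v)|^2+|dy(v')|^2,\\
S_1=\tfrac12|v'-Jv|^2=\tfrac12(|v|^2+|v'|^2)-\omega(v,v'),\qquad
S_2=|x|^2e_y+|y|^2e_x.
\end{gather*}
We have $2\omega_y(v,v')=e_y-|dy(v')-i\,dy(v)|^2$. The structure $J$
is standard up to $O(|z|^2)$, and preserves the tangent planes of
$\Sigma_1$. It follows that
$$|dy(v')-i\,dy(v)|^2\leq C(S_1+|z|^2e_y+|y|^2e_x).$$
Together with the corresponding statements for $x$, this gives
$$\beta_0(v,v')\geq\tfrac12S_2-C|z|^2(S_1+S_2).$$
The closed form $d\omega-c\,d\beta_0$ corresponds to a vector field
$\widetilde V=O(|z|^2)$ which is tangent to both disks. So the $x$-
and $y$-components of $\widetilde V$ are $O(|x||z|)$ and $O(|y||z|)$.
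The radial primitive of this form is
$$\beta_1(v,v')=\int_0^1s^2\,(\omega_x\wedge\omega_y)
\big(\widetilde V(sz),z,v,v'\big)\,ds,$$
and therefore $|\beta_1(v,v')|\leq C|z|S_2$. Thus
$\omega':=\omega-c\beta_0-\beta_1$ is closed, restricts to the area
form of each $\Sigma_i$, and near $p$ satisfies
\begin{equation}\label{slack}
\tfrac12(|v|^2+|v'|^2)-\omega'(v,v')\geq c'(S_1+S_2)
\end{equation}
with $c'>0$. If $n=4$, the proof is complete.

If $n>4$, introduce Fermi coordinates $(z,\zeta)$ about $M'$, with
projection $\pi$ onto $M'$. Let $u,u'$ be an orthonormal pair at
$(z,\zeta)$. Put $v=\pi_*u$, $v'=\pi_*u'$ and
$e_\zeta=|d\zeta(u)|^2+|d\zeta(u')|^2$. Expanding the metric in
$\zeta$, we find
$$1\geq\tfrac12(|v|^2+|v'|^2)-|\zeta|\,|\II(v,v)+\II(v',v')|
+\tfrac14e_\zeta-C|\zeta|^2.$$
The quadratic form $\II(v,v)+\II(Jv,Jv)$ has coefficients $O(|z|)$.
By minimality, it vanishes on vectors tangent to $\Sigma_1$ or to
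$\Sigma_2$. Hence $|\II(v,v)+\II(v',v')|^2\leq C(S_1+S_2)$. With
\eqref{slack}, this yields a constant $C'>0$ such that
$$\pi^*\omega'(u,u')\leq1-\tfrac14e_\zeta+C'|\zeta|^2.$$
Let $\vartheta=O(|z|)$ be a primitive of $\omega'$, and put
$\Omega=\pi^*\omega'-4C'\,d(|\zeta|^2\pi^*\vartheta)$. If
$\pi^*\omega'(u,u')\geq\frac12$, then near $p$,
$$\Omega(u,u')\leq1-\tfrac14e_\zeta-C'|\zeta|^2
+C|z||\zeta|\sqrt{e_\zeta}\leq1.$$
Otherwise $\Omega(u,u')\leq\frac12+C|\zeta|\leq1$. So $\Omega$ is the
required calibration.
\epf

\section{Regularity in dimension four}\label{four}

We now prove Theorem \ref{main}. By Theorem \ref{double}, it is
enough to show that configuration (III) is not minimizing at $p$ when
$n=4$. The difficulty is that for $q\geq3$, the components of $\Phi$
need not be polynomials in $t$ and $\eta$. The error $O(s^{2\sigma})$
in Theorem \ref{mean} may then exceed the curvature term. We shall
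see that whenever this threatens, a still larger saving of area is
available. In this section $t^\alpha$ means $w^{q\alpha}$, and orders
of vanishing are measured in $t$.

The orthogonal complement of $a$ and $\ol a$ in $\C^4$ has a basis
$e,e^*$ with $e\cdot e=e^*\cdot e^*=0$ and $e\cdot e^*=1$. By
\eqref{ab} it contains $b$, and we may write
$$\Phi=\eta\,e+\gamma\,e^*+\gamma_1\,\ol a,\qquad
F_0=t^\mu a+\eta_0\,e+\gamma_0\,e^*+(a\cdot F_0)\,\ol a,$$
where $\eta_0$ and $\gamma_0$ are $O(t^{\mu+1})$. After interchanging
and rescaling $e$ and $e^*$, we have $\eta=t^\nu+\cdots$. This is our
choice of $\eta$ in section \ref{rejoin}. Define $k\geq\nu$ and the
integer $d\geq1$ by
$$\gamma=c_1t^k+\cdots,\qquad \gamma_0=c_2t^{\mu+d}+\cdots,\qquad
c_1,c_2\neq0,$$
allowing $k=\infty$ or $d=\infty$ if the function vanishes. Put
$$\kappa=\min\{k,\ \nu+d,\ \nu+\mu\}.$$
If $k$ is finite, it is not an integer. Since $N$ is prime to $q$, we
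may then write
$$k=\ell+j\nu,\qquad \ell\in\mathbb Z,\quad 1\leq j\leq q-1.$$
The relation \eqref{null} becomes
$$\mu t^{\mu-1}\gamma_1'+\eta_0'\gamma'+\gamma_0'\eta'
+(\eta'\gamma')^\sharp=O(|t|^{\nu+3\mu-2}).$$
Its second and fourth terms have order greater than $\mu+k-2$.
Therefore
\begin{equation}\label{gammaone}
\gamma_1=-c_3t^{\nu+d}+O(|t|^{\kappa+1/q}),\qquad
c_3=\frac{c_2\,(\mu+d)\,\nu}{\mu\,(\nu+d)},
\end{equation}
where the first term may be omitted unless $\kappa=\nu+d$. There are
four cases.

\medskip
{\bf Case 1: $\kappa=k$ and $\ell<0$.} Then $k\neq\nu$, so $k>\nu$
and $b=e$. Take
$$G=ye,\qquad \sigma=k,\qquad Q=t^{-\ell}y^{q-1-j}.$$
Then $\lambda=k$ and $|\eps|=s^{\nu+k}$. By \eqref{roots},
$\dot u=2\re(\eps Ue)$, where
$$U=\frac{Q}{P_y}(t,\eta)=\frac1q\,t^{-k}+\cdots$$
is meromorphic in $w$. If $v_i=2\re\Psi_i$, with $\Psi_1,\Psi_2$
holomorphic near the boundary circle, then
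$$\oint(v_1\cdot\partial_nv_2-v_2\cdot\partial_nv_1)
=4\im\oint\Psi_1\cdot d\Psi_2.$$
Since $e\cdot e=0$, the first term of \eqref{linear} vanishes. Also
$r=2\re(\gamma e^*+\gamma_1\ol a)+O_2(|t|^{\nu+2\mu})$, so the other
two terms add up to
$$4\im\Big(\eps\oint\gamma\,dU\Big)+O(|\eps|\rho^{\nu+2\mu-k})
=-8\pi k\re(c_1\eps)+O(|\eps|\rho^{\nu+2\mu-k}).$$
Combine this with \eqref{inner} and \eqref{outer1}, and recall that
$k\leq\nu+\mu$. We obtain
$$E(f_\eps)-E(f)\leq-8\pi k\re(c_1\eps)+C\rho^{\mu}|\eps|
+C_\rho\big(|\eps|^2+s^{2k}\big),$$
with $C$ independent of $\rho$. Choose $\rho$ small, and choose
$\theta$ so that $c_1\eps>0$. Since $s^{2k}=o(|\eps|)$, the right
side is negative for small $s$. So $f$ is not minimizing at $p$.

\medskip
In the remaining cases we take $Q=1$ and
$$G=y\,e+G_1\,e^*+G_2\,\ol a.$$
Here $G_1=c_1t^\ell y^j$ if $\kappa=k$, and $G_1=0$ otherwise.
Likewise $G_2=-c_3t^dy$ if $\kappa=\nu+d$, and $G_2=0$ otherwise.
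Outside Case 1, this $G$ is a polynomial. By \eqref{expand} and
\eqref{gammaone}, we may put $\sigma=\kappa+1/q$.

\medskip
{\bf Case 2: $\kappa=k<\nu+\mu$ and $\ell\geq0$.} Here
$dG\cdot dG=2c_1\,dy\,d(t^\ell y^j)$. By Lemma \ref{move}, $f$ is not
minimizing at $p$.

\medskip
{\bf Case 3: $\kappa=\nu+d<\min\{k,\nu+\mu\}$.} By Theorem
\ref{mean}, for each small $s$ there is a $\theta$ with
$E(f_\eps)\leq E(f)+o(s^{2\kappa})$. We shall show that $f_\eps$ is
far enough from conformal that its area is less than $E(f)$.

Over the annulus $2R_0s\leq|t|\leq3R_0s$ we have $f_\eps=f+2\re\Psi$,
where
$$\Psi=\delta\,(e-c_3t^d\,\ol a),\qquad \delta=y_\eps-\eta.$$
Since $\Psi'\cdot\Psi'=0$, formulas \eqref{hopf} and \eqref{expand}
give
$$\tfrac12h(f_\eps)=(\gamma_0'+\gamma')\,\delta'
-c_3\,\mu t^{\mu-1}(t^d\delta)'+O(s^{\nu+3\mu-2}).$$
We have $k>\nu+d>\mu+d$ and $d<\mu$. So both $\gamma'\delta'$ and the
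error term are $o(s^{\mu+\kappa-2})$. In the rescaled variable,
$s^{-\nu}\delta$ approaches
$\delta_0=(\tau^N+e^{i\theta})^{1/q}-\tau^\nu$. Inserting the value
of $c_3$, we find, uniformly in $\theta$,
$$\tfrac12s^{2-\mu-\kappa}\,h(f_\eps)
=\frac{c_2\,d\,(\mu+d)}{\nu+d}\;\tau^{\mu+d-2}
\big(\tau\,\partial_\tau\delta_0-\nu\delta_0\big)+o(1).$$
The holomorphic function on the right does not vanish identically,
because $\delta_0$ is not a multiple of $\tau^\nu$. If $\mathcal E$
is the energy density of a mapping, its area density is
$$\sqrt{\mathcal E^2-4|h|^2}\leq\mathcal E-2|h|^2/\mathcal E.$$
On our annulus $\mathcal E\leq Cs^{2\mu-2}$. It follows that
$A(f_\eps)\leq E(f_\eps)-c's^{2\kappa}$ with a constant $c'>0$. Hence
$A(f_\eps)<A(f)$ for small $s$.

\medskip
{\bf Case 4: $\kappa=\nu+\mu$.} Now $k>\nu$, so $b=e$, and $a,b$ span
an isotropic plane. By hypothesis $K(a,b)>0$. Since $\sigma>\mu+\nu$,
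Theorem \ref{mean} shows that $\Av E(f_\eps)<E(f)$ for small $s$.
Once more $f$ is not minimizing at $p$.

\medskip
These cases exhaust all possibilities, and Theorem \ref{main} is
proved.
\epf

\begin{rem}
For $n\geq5$, one question about integral currents remains undecided.
Theorems \ref{two} and \ref{double} leave room for a disk of
multiplicity one with a branch point at which $q\geq3$. An example of
such a germ is $w\mapsto(w^3,w^4,w^5)$ in $\C^3$, whose last
component is not a power series in the first two. We do not know
whether such a branch point can be area-minimizing under positive
isotropic curvature. If it is, then twice the surface fails to
minimize area in every neighborhood of it.
\end{rem}

\begin{rem}
The comparison surfaces used here have more handles, or fewer
components, than the original. In this they differ from Osserman's
construction, which preserves the topological type. Our results
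therefore concern surfaces which minimize area among all topological
types. They make no assertion about mappings which minimize area only
among disks, or only among projective planes as in \cite{G13}.
\end{rem}

\end{document}
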